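# The Ulrich complexity of the permanent is exponential

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be a form whose singular locus has codimension $c$. We prove that the Ulrich complexity of $f$ is at least $1.142^{c}/\big(4(c+8)^{7/6}\big)$, in every degree $\ge 2$ and every characteristic. The best earlier bound valid in all degrees was linear in $c$. It follows that, in characteristic different from $2$, the Ulrich complexity of the $n\times n$ permanent grows exponentially in $n$. This settles a problem of Bläser, Eisenbud and Schreyer.

## 1. Introduction

Let $K$ be a field and let $f\in K[x_1,\dots,x_N]$ be a nonzero form of degree $d\ge2$. The *Ulrich complexity* $\operatorname{uc}(f)$ is the least $r\ge1$ for which there are a square matrix $A$ of linear forms and a polynomial matrix $B$ with
$$\det A=f^r,\qquad AB=f\cdot I .$$
Put
$$\Sigma=V(f,\partial_1f,\dots,\partial_Nf)\subset\mathbb A^N,\qquad c=\operatorname{codim}_{\mathbb A^N}\Sigma .$$
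If $f$ defines a smooth projective hypersurface $X$ of dimension $n\geq 1$, then $c=n+2$, and $\operatorname{uc}(f)$ is the least rank of an Ulrich bundle on $X$ [Be].

Bläser, Eisenbud and Schreyer [BES] introduced this invariant. They proposed proving that it grows exponentially for the permanent $\operatorname{per}_n$, as a possibly more accessible relative of Valiant's conjecture. They also conjectured that every $f$ satisfies
$$\operatorname{uc}(f)\ge 2^{\lceil c/2\rceil-2}.\tag{1}$$
This is the Ulrich case of the conjecture of Buchweitz, Greuel and Schreyer [BGS].

### Previous results

For a smooth hypersurface of dimension $n$ and degree $d$ in characteristic zero, the following bounds are known.

* $\operatorname{uc}\ge\sqrt{n+2}-1$ [BES, Theorem 3.1].
* Lopez, Raychaudhury and Takahashi [LRT] proved $\operatorname{uc}\ge n-1$ for odd $n\ge43$, and $\operatorname{uc}\ge n-2$ for even $n\ge 44$.
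* By the recent preprint [KO], every Ulrich rank is divisible by
$$\prod_{p\mid d}p^{\lfloor s/(p-1)\rfloor},\qquad s=\lfloor (n-1)/2\rfloor,\tag{2}$$
where $p$ runs over primes. This proves (1) for even $d$. Lopez and Takahashi [LT] obtained related divisibility results, also for certain complete intersections.

In a different direction, Erman [Er] proved (1) for generic forms of given degree and strength, in sufficiently many variables.

The bound (2) is arithmetic. It equals $1$ when all prime factors of $d$ exceed $s+1$. Thus the best bound valid in all degrees was the linear one.

For the permanent, Xie [X] recently proved that $c=2n$ in characteristic $\neq 2$. Applied to a general linear section, (2) then gives $\operatorname{uc}(\operatorname{per}_n)\ge2^{n-2}$ for even $n$ in characteristic zero. For prime $n$ it gives nothing, and the results above yield only $\operatorname{uc}(\operatorname{per}_n)\ge 2n-4$ for large $n$.

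### New results

Throughout, $\gamma=1.142$.

**Theorem 1.** *Over any field, every nonzero form $f$ of degree $d\ge2$ satisfies*
$$\operatorname{uc}(f)\ \ge\ \frac{\gamma^{c}}{4(c+8)^{7/6}}\qquad\text{and}\qquad \operatorname{uc}(f)\ \ge\ \frac{\gamma^{c}}{2\,d^{7/6}} .$$
*In particular, every Ulrich bundle on a smooth hypersurface of dimension $n$ and degree at least $2$ has rank at least $\gamma^{n+2}/\big(4(n+10)^{7/6}\big)$.*

**Theorem 2.** *If $\operatorname{char}K\ne2$, then for every $n\ge2$,*
$$\operatorname{uc}(\operatorname{per}_n)\ \ge\ \frac{1.3^{\,n}}{2\,n^{7/6}} .$$

The constant $1.3$ uses Xie's theorem. In §5 we also prove directly that $c\ge n/3$ in characteristic zero, so exponential growth there does not depend on [X].

Both theorems come from an inequality for arbitrary graded matrix factorizations. A *graded matrix factorization* of $f$ of size $m$ consists of:

* graded free modules $F_0$ and $F_1$ over the polynomial ring, with generators in degrees $u_1,\dots,u_m$ and $v_1,\dots,v_m$ respectively;
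* a map $A:F_1\to F_0$ of degree $0$ and a map $B:F_0\to F_1$ of degree $d$, with $AB=f$ and $BA=f$.

Put
$$P(t)=\sum_i t^{u_i}-\sum_i t^{v_i}\in\mathbb Z[t^{\pm1}],\qquad \zeta=e^{2\pi i/d}\in\mathbb C .$$

**Theorem 3.** *For every graded matrix factorization of $f$ and every integer $k\ge2$ invertible in $K$,*
$$|P(\zeta)|\ \le\ (2m)^k\,d(d-1)^{c-1}\sin^c\!\Big(\frac{\pi}{kd}\Big)\ \le\ (2m)^k\Big(\frac{\pi}{k}\Big)^{c}.$$

We do not reach the base $\sqrt2$ in (1), so that sharper conjecture remains open in odd degree. For fixed $d$, Theorem 1 is exponentially stronger than (2) when $\prod_{p\mid d}p^{1/(2p-2)}<\gamma$. This holds, for example, when $d$ is a power of a prime $p\ge11$. When $d$ has a prime factor at most $7$, the bound (2) is stronger. Theorem 2 does not bound the ordinary determinantal complexity of the permanent.

### Method and credit

Our construction has parallels in Chapman's thesis [Ch], which uses two devices.

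1. Tensor products are twisted by a root of unity so that the represented forms add. This is how linearizations of forms are constructed in [Ch, Chapter 1]; compare [BH].
2. An element is decomposed into eigenvectors for conjugation by another element that has a central power.

To obtain a lower bound, we tensor $k$ copies of a factorization, twisted so that their forms $f,\omega f,\dots,\omega^{k-1}f$ add to zero. The result is a complex. Decomposing its differential under conjugation by the cyclic shift reveals a grading by $\mathbb Z/kd$. This grading forces homology of dimension about $|P(\zeta)|(kd/2\pi)^c$, while the Jacobian ideal allows at most $(2m)^k(d/2)^c$. The degree cancels, and the comparison is useful once $k>\pi$.

The use of cyclic powers follows Atiyah's construction of Adams operations [At] and its version for matrix factorizations [BMTW]. Comparing such a trace with the size of the homology is the idea of Walker's proof of the total rank conjecture [W]. Lemma 5 is a Lefschetz formula of the kind found in [PV]. That the Jacobian ideal acts null-homotopically is standard. We prove all that we need of these.

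Extending $K$ does not change $c$ and cannot increase $\operatorname{uc}$. We therefore assume that $K$ is algebraically closed.

## 2. Restriction to a linear subspace

Fix a graded matrix factorization and put $F=F_0\oplus F_1$, with $F_0$ even and $F_1$ odd. Extend $A$ and $B$ by zero to odd endomorphisms of $F$. Then
$$A^2=B^2=0,\qquad AB+BA=f .$$
Put $D=A+B$, so that $D^2=f$. Differentiating this matrix identity gives the first of the two identities
$$D(\partial_iD)+(\partial_iD)D=\partial_if,\qquad DB+BD=f.\tag{3}$$

A general linear subspace $L\subset K^N$ of dimension $c$ satisfies $L\cap\Sigma=\{0\}$ and $f|_L\ne0$. Let $S=K[z_1,\dots,z_c]$ be its coordinate ring. We restrict $F$, $A$, $B$, $f$, the $\partial_if$ and the identities (3) to $L$, keeping the same notation. This changes neither $m$ nor $P$.

The forms $\partial_if$ have degree $d-1$ and generate an ideal of finite colength in $S/(f)$. Hence $c-1$ general linear combinations $g_1,\dots,g_{c-1}$ of them form a system of parameters of $S/(f)$. Put $g_c=f$. We obtain:

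**(a)** The forms $g_1,\dots,g_c$ are a regular sequence in $S$, in any order. The ring $S/(g_1,\dots,g_c)$ has length $d(d-1)^{c-1}$ and top degree $cd-2c+1$.

**(b)** For each $i$ there is an odd $S$-linear endomorphism $h_i$ of $F$ with $Dh_i+h_iD=g_i$.

## 3. The twisted tensor power

Fix $k\ge2$ invertible in $K$ and a primitive $k$th root of unity $\omega\in K$. Let $C=F^{\otimes k}$, with tensor products over $S$ and factors numbered $0,\dots,k-1$. It has an internal degree and a parity $|\cdot|$.

For an odd endomorphism $\varphi$ of $F$, put
$$\varphi^{(j)}(y_0\otimes\dots\otimes y_{k-1})=(-1)^{|y_0|+\dots+|y_{j-1}|}\,y_0\otimes\dots\otimes\varphi y_j\otimes\dots\otimes y_{k-1}.$$
Such operators anticommute when they act on different factors. Define
$$\alpha=\sum_{j=0}^{k-1}A^{(j)},\qquad \beta=\sum_{j=0}^{k-1}\omega^jB^{(j)},\qquad \delta=\alpha+\beta .$$
Then $\alpha^2=\beta^2=0$ and $\alpha\beta+\beta\alpha=\sum_j\omega^jf=0$. So $(C,\delta)$ is a $\mathbb Z/2$-graded complex of free $S$-modules, of total rank $(2m)^k$.

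Write $H(\cdot)$ for total homology with respect to $\delta$, and put
$$\overline C=C/(g_1,\dots,g_c)C .$$
Dimensions of homology groups are taken over $K$.

**Lemma 4.** *$\dim H(\overline C)=2^c\dim H(C)$. In particular, $H(C)$ is finite-dimensional.*

*Proof.* The part of $\delta$ acting on factor $0$ is $D^{(0)}$, and the other parts anticommute with $h_i^{(0)}$. So (b) gives
$$\delta h_i^{(0)}+h_i^{(0)}\delta=g_i .$$
Let $W=C/(g_1,\dots,g_{i-1})C$. The displayed identity descends to $W$, so $g_i$ acts as zero on $H(W)$. By (a), $g_i$ is injective on $W$. The long exact homology sequence therefore breaks into
$$0\to H(W)\to H(W/g_iW)\to H(W)\to0 .$$
Each of the $c$ steps doubles the dimension, and $\overline C$ is finite-dimensional. ∎

### The grading by $\mathbb Z/kd$

Let $\sigma$ be the cyclic shift with the Koszul sign:
$$\sigma(y_0\otimes\dots\otimes y_{k-1})=(-1)^{|y_{k-1}|(|y_0|+\dots+|y_{k-2}|)}\,y_{k-1}\otimes y_0\otimes\dots\otimes y_{k-2}.$$
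It is $S$-linear and preserves degree and parity. It satisfies $\sigma^k=1$ and $\sigma\varphi^{(j)}=\varphi^{(j+1)}\sigma$, with indices modulo $k$. Consequently
$$\sigma\alpha=\alpha\sigma,\qquad \sigma\beta=\omega^{-1}\beta\sigma.\tag{4}$$
Thus $\delta=\alpha+\beta$ is the eigenvector decomposition of $\delta$ under conjugation by $\sigma$.

Since $k$ is invertible, $C$ is the direct sum of the eigenspaces of $\sigma$. Give an element of degree $a$ and eigenvalue $\omega^l$ the *weight*
$$a+dl\in\mathbb Z/kd .$$
By (4), $\alpha$ preserves $(a,l)$, and $\beta$ changes it to $(a+d,l-1)$. Hence **$\delta$ preserves weight**. Multiplication by $z_i$ raises weight by $1$.

Let $\xi=e^{2\pi i/(kd)}\in\mathbb C$, so that $\xi^k=\zeta$. For a finite-dimensional space $U$ graded by parity and weight, put
$$\chi(U)=\sum_{w\in\mathbb Z/kd}\xi^w\big(\dim U_{\mathrm{even},w}-\dim U_{\mathrm{odd},w}\big)\in\mathbb C .$$
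This makes sense in any characteristic, and $|\chi(U)|\le\dim U$.

**Lemma 5.** *$(1-\xi)^c\,\chi(H(C))=P(\zeta)$.*

*Proof.* Let $W_i=C/(z_1,\dots,z_i)C$. For each weight $w$ there is an exact sequence of $\mathbb Z/2$-graded complexes
$$0\to (W_{i-1})_{w-1}\xrightarrow{z_i}(W_{i-1})_w\to (W_i)_w\to0 .$$
By Lemma 4 and induction, each $H(W_i)$ is finite-dimensional, and $\chi(H(W_i))=(1-\xi)\chi(H(W_{i-1}))$. The space $W_c$ is finite-dimensional, so $\chi(H(W_c))=\chi(W_c)$. It remains to prove $\chi(W_c)=P(\xi^k)$.

The tensor products of the homogeneous generators of $F$ form a basis of $W_c$, which $\sigma$ permutes up to sign.

Consider an orbit of length $s>1$. Its span has a single degree and parity. The eigenvalues of $\sigma$ on this span are the $s$ distinct $s$th roots of a scalar. Their exponents $l$ form a coset of $(k/s)\mathbb Z/k\mathbb Z$. The sum of $\xi^{dl}$ over this coset is zero, so the orbit contributes nothing to $\chi$.

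The remaining basis vectors are $e^{\otimes k}$, where $e$ is a generator of $F$.

* If $e$ is even of degree $u$, then $e^{\otimes k}$ is even and fixed by $\sigma$. It contributes $\xi^{ku}$.
* If $e$ is odd of degree $v$ and $k$ is odd, then $e^{\otimes k}$ is odd and fixed by $\sigma$. It contributes $-\xi^{kv}$.
* If $e$ is odd of degree $v$ and $k$ is even, then $e^{\otimes k}$ is even with eigenvalue $-1=\omega^{k/2}$. It contributes $\xi^{kv+kd/2}=-\xi^{kv}$.

The total is $P(\xi^k)$. ∎

Since $|1-\xi|=2\sin(\pi/kd)$, Lemmas 4 and 5 give
$$|P(\zeta)|\ \le\ \sin^c\!\Big(\frac\pi{kd}\Big)\,\dim H(\overline C).\tag{5}$$

**Proof of Theorem 3.** By (a), $\dim H(\overline C)\le\dim\overline C=(2m)^kd(d-1)^{c-1}$. Insert this in (5). The second inequality follows from $\sin x\le x$. ∎

## 4. A bound in terms of the rank

Now let $A$ be a matrix of linear forms with $\det A=f^r$ and $AB=f\cdot I$. Then $B=fA^{-1}$ is homogeneous of degree $d-1$ and $BA=f\cdot I$. So $(A,B)$ is a graded matrix factorization with
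$$m=rd,\qquad u_i=0,\qquad v_i=1,\qquad P(t)=rd(1-t).$$
The factor $(2m)^k$ in Theorem 3 still involves $d$. The next proposition removes this dependence. It is needed only for the first inequality of Theorem 1.

**Proposition 6.** *If $c\ge k+1$, then $\dim H(\overline C)\le\big(4(c+k)r\big)^k d^{\,c}$.*

*Proof.* Conjugating $\alpha+\beta$ by the operator that acts as $\lambda^a$ in degree $a$ gives $\alpha+\lambda^d\beta$. So all the operators $\alpha+\lambda^d\beta$ with $\lambda\neq0$ have the same rank on $\overline C$, and the rank of $\alpha$ is no larger. Hence
$$\dim H(\overline C)\le\dim H(\overline C,\alpha).\tag{6}$$
Here $(C,\alpha)$ is an ordinary complex of graded modules, in homological degrees $0,\dots,k$. Its $p$th term $C_p$ is a sum of copies of $S(-p)$.

Put
$$T=S/(g_1,\dots,g_{c-k-1}),\qquad Y=\operatorname{Proj}T,\qquad Z=\operatorname{Proj}T/(f).$$
Then $Y$ and $Z$ are complete intersections in $\mathbb P(L)$, of dimensions $k$ and $k-1$, and $\deg Z\le d^{c-k}$.

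*Step 1: a local normal form.* Each closed point of $Z$ is a smooth point of the original hypersurface in $\mathbb P^{N-1}$, because $L\cap\Sigma=\{0\}$. Let $\mathcal O$ be the local ring of $\mathbb P^{N-1}$ at such a point.

The cokernel of the original matrix $A$ has projective dimension one over $\mathcal O$ and is killed by $f$. It is therefore maximal Cohen–Macaulay over the regular ring $\mathcal O/(f)$, hence free. Its rank is $r$, since $\det A=f^r$. So in suitable local bases,
$$A=\operatorname{diag}(I_{m-r},\,fI_r),\qquad B=\operatorname{diag}(fI_{m-r},\,I_r).\tag{7}$$
This normal form restricts to any subscheme.

In particular, $E=\operatorname{coker}A|_Z$ is locally free of rank $r$, and $B$ embeds it as a subbundle of $\mathcal O_Z(d-1)^m$. There is also an exact sequence of vector bundles
$$\cdots\xrightarrow{A}\mathcal O_Z(-d)^m\xrightarrow{B}\mathcal O_Z(-1)^m\xrightarrow{A}\mathcal O_Z^m\to E\to0.\tag{8}$$
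Let $V=E^{\otimes k}$.

*Step 2: cohomology of $V$.* Write $h^*=\sum_q h^q$. We claim that
$$h^*(Z,V(j))\le r^kd^{\,c-1}(c+k)^{k-1}\qquad(-kd\le j\le cd).\tag{9}$$

Cut by general hyperplanes to obtain $Z=Z_{k-1}\supset\dots\supset Z_0$, with $\dim Z_b=b$. Put $V_b=V|_{Z_b}$, and let $\eta_b$ be the maximum of $h^*(V_b(j))$ for $-kd\le j\le cd$. Then $\eta_0=r^k\deg Z\le r^kd^{c-k}$.

Let $b\ge1$. The complete intersection $Z_b$ satisfies:

* $H^0(\mathcal O(j))=0$ for $j<0$;
* $H^q(\mathcal O(j))=0$ for $0<q<b$ and all $j$;
* $H^b(\mathcal O(j))=0$ for $j\ge(c-k)d$.

Since $V_b$ embeds in a sum of copies of $\mathcal O(k(d-1))$, we have $H^0(V_b(-kd))=0$.

The $k$th tensor power of the resolution (8) resolves $V_b$. Its $p$th term is a sum of bundles $\mathcal O(-a)$ with $a\le pd$. For $q\ge1$, only $H^b$ of the term with $p=b-q<k$ can contribute to $H^q(V_b(cd))$. That group vanishes, because $cd-a\ge(c-k)d$. Thus $H^q(V_b(cd))=0$ for $q\ge1$.

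The sequences $0\to V_b(i-1)\to V_b(i)\to V_{b-1}(i)\to0$ now give, for $-kd\le j\le cd$ and $q\ge1$,
$$h^0(V_b(j))\le\sum_{-kd<i\le j}h^0(V_{b-1}(i)),\qquad h^q(V_b(j))\le\sum_{j<i\le cd}h^{q-1}(V_{b-1}(i)).$$
Adding these gives $\eta_b\le(c+k)d\,\eta_{b-1}$, which proves (9).

*Step 3: homology sheaves.* Let $\mathcal C$ be the complex of sheaves on $Y$ associated with $(C\otimes_ST,\alpha)$. We claim that
$$\mathcal H_p(\mathcal C)\cong V(-pd)^{\oplus\binom{k-1}{p}}.\tag{10}$$

Right exactness of the tensor product gives $\mathcal H_0(\mathcal C)=V$. Since $\alpha B^{(j)}+B^{(j)}\alpha=f$ for every $j$, the operators $\theta_j=B^{(j)}-B^{(0)}$, for $1\le j\le k-1$, anticommute with $\alpha$. The products $\theta_{j_1}\cdots\theta_{j_p}$ with $j_1<\dots<j_p$ therefore define a map from the right side of (10) to the left side.

We check locally that this map is an isomorphism. Off $Z$, both sides vanish. At a point of $Z$, the normal form (7) splits $\mathcal C$ into an acyclic complex and $r^k$ copies of the Koszul complex on $(f,\dots,f)$. The splitting is compatible with the $B^{(j)}$.

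On this Koszul complex, with exterior generators $e_0,\dots,e_{k-1}$, the operator $B^{(j)}$ is multiplication by $e_j$. We have $\alpha e_0=f$ and $\alpha(e_j-e_0)=0$. Since $f$ is a nonzerodivisor on $Y$, the homology is the exterior algebra over $\mathcal O_Z$ on the elements $e_j-e_0$. This proves (10).

*Step 4: return to modules.* We have $H^0(\mathcal O_Y(j))=T_j$, and $H^q(\mathcal O_Y(j))=0$ for $0<q<k$. So the hypercohomology spectral sequence with $E_1^{-p,q}=H^q(\mathcal C_p(j))$ has only the rows $q=0$ and $q=k$. A differential between these rows would move $k+1$ columns, which is impossible since $0\le p\le k$.

Thus the bottom row of $E_2$ survives. This row is $H(C\otimes T,\alpha)_j$, the part of the total homology in internal degree $j$. The other hypercohomology spectral sequence, with (9) and (10), now gives for $0\le j<cd$
$$\dim H(C\otimes T,\alpha)_j\le\sum_p h^*\big(\mathcal H_p(\mathcal C)(j)\big)\le2^{k-1}r^kd^{\,c-1}(c+k)^{k-1}.$$

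For a complex $W$ of graded modules, put $\nu(W)=\sum_{j<cd}\dim H(W,\alpha)_j$. Since $C$ vanishes in negative degrees,
$$\nu(C\otimes T)\le2^{k-1}r^kd^{\,c}(c+k)^k .$$
If $g$ is a homogeneous nonzerodivisor on $W$, the long exact sequence gives $\nu(W/gW)\le2\nu(W)$. Applying this to the $k+1$ remaining forms $g_{c-k},\dots,g_c$ yields
$$\nu(\overline C)\le4^kr^kd^{\,c}(c+k)^k.$$
By (a), $\overline C$ lives in degrees at most $k+cd-2c+1$, which is less than $cd$. So $\nu(\overline C)=\dim H(\overline C,\alpha)$, and (6) finishes the proof. ∎

## 5. Proofs of Theorems 1 and 2

**Proof of Theorem 1.** Take $k=7$, unless $\operatorname{char}K=7$, in which case take $k=8$. We have
$$\gamma^6<2.22<7/\pi,\qquad \gamma^7<2.54<8/\pi .$$
So $k/\pi>\gamma^{k-1}$ in both cases.

Let $r=\operatorname{uc}(f)$, and take $(A,B)$ as in §4. Since $\sin(\pi/d)\ge2/d$ for $d\ge2$,
$$|P(\zeta)|=2rd\sin(\pi/d)\ge4r .$$
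Theorem 3 gives $4r\le(2rd)^k(\pi/k)^c$. Hence
$$(2rd)^{k-1}\ge d^{-1}\gamma^{(k-1)c},$$
and so $2rd\ge d^{-1/6}\gamma^c$. This is the second inequality.

The first inequality is trivial for $c\le8$, since its right side is then less than $1$. For $c\ge9$, inequality (5) and Proposition 6 give
$$4r\le(4r)^k(c+k)^k(\pi/k)^c .$$
Therefore
$$4r\ge\gamma^c(c+k)^{-k/(k-1)}\ge\gamma^c(c+8)^{-7/6}.\qquad∎$$

**Proof of Theorem 2.** Xie [X, Corollary 1.2] proves the following: if $n\ge2$ and $\operatorname{char}K\ne2$, the singular locus of $\{\operatorname{per}_n=0\}$ has codimension $2n$ in $\mathbb A^{n^2}$. Apply the second inequality of Theorem 1 with $d=n$ and $c=2n$, and use $\gamma^2>1.3$. ∎

The following weaker estimate already suffices for exponential growth.

**Proposition 7.** *In characteristic zero, the singular locus of $\operatorname{per}_n$ has codimension $c\ge n/3$. Hence $\operatorname{uc}(\operatorname{per}_n)\ge 1.045^{\,n}/(2n^{7/6})$, independently of [X].*

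*Proof.* Suppose that $3c+1\le n$, and take a component of $\Sigma$ of codimension $c$. It is stable under scaling each row. Since $c<n$, no row vanishes identically on it. So it defines a closed subvariety $W\subset(\mathbb P^{n-1})^n$ of codimension $c$.

The class of $W$ in the Chow ring is nonzero. Hence there are integers $c_1,\dots,c_n\ge0$ with sum $c$ such that $W$ meets every product of linear subspaces of dimensions $c_1,\dots,c_n$. Let $c_1,\dots,c_s$ be the positive ones, so $s\le c$. Permuting rows preserves $\Sigma$, so we may order the rows as we like. We construct such a product that misses $W$.

For $i\le s$, let $G_i$ be a square matrix with rows and columns indexed by $0,\dots,c_i$. Its row $0$ is a variable nonzero vector $(b_{i0},\dots,b_{ic_i})$. For $a\geq1$, its row $a$ has entry $a$ in column $a$ and zeros elsewhere. Put $G=\bigoplus_i G_i$ and
$$M=\begin{pmatrix}G&U\\ J&\Delta\end{pmatrix}\oplus I ,$$
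where:

* $\Delta=\operatorname{diag}(w_0,\dots,w_c)$, with fixed distinct $w_l$;
* $J$ is an all-ones matrix;
* $U$ is zero in the $s$ variable rows and all ones in its other rows.

The first summand has size $2c+s+1\le n$, and $I$ pads the size to $n$. All rows other than the variable ones are fixed and nonzero. So these matrices parametrize a product of linear subspaces of the required dimensions.

Put
$$Q_i(\tau)=b_{i0}\prod_{a=1}^{c_i}(\tau+a)+\sum_{a=1}^{c_i}b_{ia}\,\tau\prod_{\substack{1\le a'\le c_i\\ a'\ne a}}(\tau+a'),\qquad \prod_{i=1}^s Q_i(\tau)=\sum_{j=0}^cq_j\tau^j .$$
Evaluating at $\tau=0,-1,\dots,-c_i$ shows that $Q_i\ne0$. So some $q_j$ is nonzero.

The coefficient $q_j$ is the total weight of the partial matchings in $G$ that leave exactly $j$ rows unmatched, none of them variable. To complete such a matching in $M$, one chooses $j$ indices of $\Delta$. One then matches the unmatched rows of $G$ to those columns, and those rows to the unmatched columns of $G$. The remaining indices of $\Delta$ use the diagonal. Thus
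$$\operatorname{per}M=\sum_{j=0}^c(j!)^2q_j\,e_{c+1-j}(w_0,\dots,w_c),$$
where the $e_i$ are the elementary symmetric polynomials. This is an identity in the $w_l$, so the partial derivative of the permanent with respect to the entry $w_l$ is
$$\sum_{j=0}^c(j!)^2q_j\,e_{c-j}(w_0,\dots,\widehat{w_l},\dots,w_c).$$

The vectors $\big(e_{c-j}(w_0,\dots,\widehat{w_l},\dots,w_c)\big)_j$ are the coefficient vectors of the polynomials $\prod_{l'\ne l}(\tau+w_{l'})$. These $c+1$ polynomials are linearly independent. So one of the partial derivatives is nonzero, and $M\notin\Sigma$. This contradiction proves $c\ge n/3$.

The bound on $\operatorname{uc}$ follows from Theorem 1, because $1.045^3<\gamma$. ∎

## 6. Further consequences

Theorem 3 applies whenever $|P(\zeta)|$ is not too small compared with $m$. With $k$ chosen as in §5, it gives, for $0<\varepsilon\le1$,
$$|P(\zeta)|\ge2m\varepsilon\quad\Longrightarrow\quad 2m\ge\varepsilon^{1/6}\gamma^c.\tag{11}$$

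**Corollary 8.**

1. *If $m\times m$ matrices $X_1,\dots,X_N$ satisfy $(\sum x_iX_i)^d=f\cdot I$, with $m\geq1$, then $m\ge\gamma^c/(2d^{1/6})$. Thus finite linearizations in the sense of [Ch] necessarily have size exponential in $c$ for fixed $d$.*
2. *Let $E\neq0$ be an arithmetically Cohen–Macaulay bundle on a smooth hypersurface of dimension $n\ge1$ and degree $d\geq2$. Suppose that $E$ has no summand $\mathcal O(j)$ and that $\bigoplus_jH^0(E(j))$ is generated in one degree. Then $\operatorname{rank}E\ge\gamma^{n+2}/(2d^{4/3})$.*
3. *In characteristic zero, let $X\subset\mathbb P^{n+s}$ be a smooth complete intersection of $s$ hypersurfaces, whose largest degree is $d\ge2$. Then every Ulrich bundle on $X$ has rank at least $\gamma^{n+s+1}/(2^sd^{s/6}\deg X)$.*

*Proof.* (1) Take $A=\sum x_iX_i$ and $B=A^{d-1}$. Then $|P(\zeta)|=2m\sin(\pi/d)$. Apply (11) with $\varepsilon=1/d$.

(2) Twist so that the generators have degree $0$. By [Ei], the minimal presentation belongs to a matrix factorization without unit entries. So $u_i=0$ and $1\le v_i\le d-1$. Hence
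$$\operatorname{Re}P(\zeta)=\sum_i\big(1-\cos(2\pi v_i/d)\big)\ge2m\sin^2(\pi/d)\ge 2m/d^2 .$$
Also $m\le\sum v_i=\deg\det A=d\cdot\operatorname{rank}E$. Apply (11).

(3) A general form $f$ of degree $d$ in the ideal of $X$ defines a smooth hypersurface. Off $X$ this is Bertini's theorem. Along $X$ it holds because $f$ can be taken as one of the defining equations. So $c=n+s+1$.

An Ulrich module of rank $r$ on $X$ has a linear resolution $G_\bullet$ over the polynomial ring, with $\operatorname{rank}G_i=r\deg X\binom si$ [ES]. By [Ei, §7], there are maps $\phi_j:G_i\to G_{i+2j-1}$ of degree $jd$, with $\phi_0$ the differential, such that $(\sum_j\phi_j)^2=f$. They give a graded matrix factorization on
$$F_0=\bigoplus_i G_{2i}(id),\qquad F_1=\bigoplus_i G_{2i+1}(id).$$
It has $2m=2^sr\deg X$ and $P(\zeta)=r\deg X\,(1-\zeta)^s$. Apply (11) with $\varepsilon=d^{-s}$. ∎
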